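\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}{Problem}[section]
\newtheorem*{claim-no}{Claim}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Homeo}{\mathrm{Homeo}_{+}[0,1]}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title[Outer automorphism groups of factors]{Not every Polish group is the outer automorphism group of a factor}
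\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a negative answer to the question of whether every Polish group is the outer automorphism group of a II$_1$ factor. Our main result is that, for a full factor $M$ of any type with separable predual, some neighborhood of the identity in $\Out(M)$ embeds uniformly into a Hilbert space. It follows that $c_0$ is not a topological subgroup of $\Out(M)$, and that every homomorphism from $\Homeo$ to $\Out(M)$ is trivial. The group $\Homeo$ is not isomorphic, even abstractly, to the outer automorphism group of any factor with separable predual, full or not. The proof regards $\Out(M)$ as the orbit space of a Polish groupoid, and classifies the objects near the identity by means of a functor, namely the ground state of a twisted Laplacian. An example coming from a treeable groupoid shows that the whole of $\Out(M)$ need not embed uniformly into a Hilbert space.
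\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic test of how rich a class of mathematical objects is consists in asking which groups occur as the symmetry groups of its members. For von Neumann factors the relevant group is the \emph{outer automorphism group} $\Out(M)=\Aut(M)/\Inn(M)$. Throughout this paper factors have separable predual, so that $\Aut(M)$ is a Polish group. The factor $M$ is \emph{full} when $\Inn(M)$ is closed \cite{C74}, and this is exactly the case in which $\Out(M)$ is Polish in the quotient topology. The \emph{realization problem} asks which Polish groups arise in this way, and first of all whether all of them do.

Connes proved that $\Out(M)$ is countable when $M$ is the factor of a property (T) group \cite{C80}, but complete computations had to wait for Popa's deformation/rigidity theory. Since then larger and larger classes of groups have been realized by II$_1$ factors: the compact abelian groups by Ioana, Peterson, and Popa \cite{IPP}, the finitely presented groups by Popa and Vaes \cite{PV}, the countable groups by Vaes \cite{V08}, and the compact groups by Falgui\`eres and Vaes \cite{FV}. Further examples are due to Deprez \cite{D}. The most general result of which we are aware is the theorem of Vaes \cite{V24}, which realizes the so-called centralizer groups, and among them every locally compact Polish group. Factors of type III$_1$ are considered in the recent work of Novac and Vaes \cite{NV}. In the opposite direction, to our knowledge no Polish group has so far been excluded. The evident constraint is that $\Out(M)$ is a quotient of a closed subgroup of the unitary group of a Hilbert space. However Gao and Pestov have shown that, for instance, every abelian Polish group is such a quotient \cite{GP}.

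In this paper we find an obstruction. We prove that if $M$ is a full factor of any type, then \emph{some neighborhood of the identity in $\Out(M)$, with the left uniformity, embeds uniformly into a Hilbert space} (Theorem~\ref{Theorem: main}). As a consequence the additive group of $c_0$ is not a topological subgroup of $\Out(M)$, and neither is any universal Polish group (Corollary~\ref{Corollary: c0}). For the group $\Homeo$ of increasing homeomorphisms of the interval the conclusion is stronger. Every homomorphism from $\Homeo$ to the outer automorphism group of a full factor is trivial (Theorem~\ref{Theorem: Homeo}), and \emph{no factor, full or not, has outer automorphism group abstractly isomorphic to $\Homeo$} (Theorem~\ref{Theorem: abstract}). We also show that the obstruction is necessarily local: there is a full II$_1$ factor whose outer automorphism group, taken as a whole, has no uniform embedding into a Hilbert space (Theorem~\ref{Theorem: global}).

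Our argument can be phrased in terms of the idea, developed by Lupini in \cite{L} following Elliott \cite{E}, that a classification problem should be treated as a Polish groupoid, and that a classifying map should be a functor, defined on arrows as well as on objects. The group $\Out(M)$ is the orbit space of the Polish groupoid whose objects are the automorphisms of $M$ and whose arrows are the intertwining unitaries. When $M$ is full the orbit equivalence relation has a Borel selector, but an arbitrary selector says nothing about the geometry of the quotient. We construct instead a functor that attaches to every automorphism $\alpha$ a Hilbert space and a Laplacian, which measures how far an element of $M$ is from intertwining $\alpha$ with the identity. Near the identity this Laplacian has a unique ground state. By functoriality the matrix coefficients of the ground state depend only on the class of $\alpha$, and we show that they are complete invariants in a uniformly continuous way.

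Several ingredients come from elsewhere. Fullness enters through the spectral gap theorems of Connes \cite{C76} and Marrakchi \cite{M}, and through a theorem of Ando and Haagerup \cite{AH}. Spectral relaxations of alignment problems are familiar for finite graphs; see \cite{AKK} on unique games over expanders and \cite{BSS} on connection Laplacians. The argument excluding uniform embeddings is due to Krivine--Maurey, Raynaud, and Kalton \cite{KM,R83,Ka}, and our example adapts a Fourier-analytic estimate of Khot and Naor \cite{KN}.

Section~\ref{Section: notation} fixes the notation and states the known results that we use. The functor is constructed in Section~\ref{Section: functor}, and the main theorem is deduced in Section~\ref{Section: classification}. Section~\ref{Section: excluded} contains the applications to the realization problem, and Section~\ref{Section: treeable} the example. Some remaining questions are collected in Section~\ref{Section: problems}.

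\section{Notation and preliminaries}\label{Section: notation}

\subsection{Uniform embeddings}

\begin{definition}
Suppose that $G$ is a Polish group and $V\subset G$. A map $\Phi$ from $V$ to a Hilbert space is a \emph{uniform embedding} if, for all sequences $(g_n)$ and $(h_n)$ in $V$,
\[
g_n^{-1}h_n\to 1\quad\text{if and only if}\quad\|\Phi(g_n)-\Phi(h_n)\|\to 0.
\]
\end{definition}

Equivalently $\Phi$ is injective, and both $\Phi$ and $\Phi^{-1}$ are uniformly continuous for a compatible left-invariant metric on $G$. A Hilbert space embeds uniformly into a Hilbert sphere by means of the positive definite kernel $e^{-\|x-y\|^2}$. We can and will therefore assume that uniform embeddings are bounded.

\subsection{Factors in standard form}

We refer to \cite{H} for the following facts. Suppose that $M$ is a factor, and $H=L^2(M)$ is its standard Hilbert space. This is an $M$-bimodule with an antiunitary involution $\xi\mapsto\xi^*$ such that $(a\xi b)^*=b^*\xi^*a^*$. For $\xi\in H$ define the normal positive functionals
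\[
\psi_\xi(a)=\langle a\xi,\xi\rangle\quad\text{and}\quad\rho_\xi(a)=\langle\xi a,\xi\rangle .
\]
Every normal positive functional is equal to $\psi_\xi=\rho_\xi$ for a unique $\xi$ in the positive cone of $H$. For $\xi\in H$ we denote by $|\xi|$ the vector in the positive cone that represents $\rho_\xi$. Thus $|u\xi|=|\xi|$ for $u$ in the unitary group $U(M)$, and
\begin{equation}\label{eq: PS}
\big\||\xi|-|\xi'|\big\|^2\leq\|\rho_\xi-\rho_{\xi'}\|\leq(\|\xi\|+\|\xi'\|)\,\|\xi-\xi'\| .
\end{equation}

Every $\alpha\in\Aut(M)$ has a canonical unitary implementation on $H$, which we also denote by $\alpha$. It commutes with the involution and satisfies $\alpha(a\xi b)=\alpha(a)\alpha(\xi)\alpha(b)$. The implementation of $\Ad(u)$ is $\xi\mapsto u\xi u^*$. The Polish topology of $\Aut(M)$ is the topology of pointwise norm convergence on the predual, and it coincides with the topology of pointwise norm convergence on $H$. The class of $\alpha$ in $\Out(M)$ is denoted by $[\alpha]$.

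\begin{lemma}\label{Lemma: unitary}
Suppose that $x\in M$ is a contraction, $F\subset H$ is a finite set of unit vectors, and $\eta>0$. There is $u\in U(M)$ such that $\|(u-x)\xi\|\leq(1-\|x\xi\|^2)^{1/2}+\eta$ for every $\xi\in F$.
\end{lemma}

\begin{proof}
Let $x=w|x|$ be the polar decomposition, and $e=w^*w$. If $e$ is finite, then $w$ extends to a unitary. Otherwise pick projections $e_j$ increasing to $e$ with $e-e_j$ infinite. Then $1-e_j$ and $1-we_jw^*$ are infinite, hence equivalent, and so $we_j$ extends to a unitary. In both cases there are unitaries $u_j$ with $u_j|x|\to x$ strongly. It remains to note that $\|(1-|x|)\xi\|^2\leq1-\|x\xi\|^2$.
\end{proof}

\subsection{Spectral gap}

\begin{proposition}[Connes, Marrakchi]\label{Proposition: gap}
Suppose that $M$ is a full factor that is not of type I. There are a faithful normal state $\varphi$, represented by $\xi_0$ in the positive cone, self-adjoint vectors $\xi_1,\ldots,\xi_d\in H$, and $C\geq1$ such that, for every $x\in M$,
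\begin{align}
\|x\xi_k\|&\leq C\|x\xi_0\|\qquad(0\leq k\leq d),\label{eq: bounded}\\
\|(x-\varphi(x))\xi_0\|^2&\leq\sum_{k=0}^d\|\xi_kx-x\xi_k\|^2 .\label{eq: gap}
\end{align}
\end{proposition}

\begin{proof}
Since we can rescale the vectors and split them into real and imaginary parts, it is enough to obtain \eqref{eq: gap} up to a constant, for finitely many vectors that satisfy \eqref{eq: bounded} together with their adjoints.

If $M$ is of type II$_1$ with trace $\tau$, then $M$ does not have property $\Gamma$ \cite{C74}. By \cite[Theorem 2.1]{C76} there are finitely many unitaries $u_k$ such that $\|x-\tau(x)\|_2^2$ is bounded by a constant multiple of $\sum_k\|u_kx-xu_k\|_2^2$.

If $M$ is of type III, then \cite[Theorem A]{M} gives a normal state $\varphi$ and finitely many positive vectors $\xi_k$ with $\psi_{\xi_k}\leq\varphi$ for which \eqref{eq: gap} holds up to a constant. We can assume that $\varphi$ is faithful, because the corner of $M$ cut by its support is isomorphic to $M$.

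Suppose finally that $M=N\mathbin{\overline\otimes}B(\ell^2)$, where $N$ is a II$_1$ factor, necessarily full. Choose unitaries $u_k\in N$ as above. Put $t_j=2^{-j/2}$ for $j\geq1$, and consider the vectors
\[
\xi_0=\sum_jt_je_{jj},\qquad\xi'=\sum_jt_je_{j+1,j},\qquad u_k\otimes e_{11}.
\]
They belong to $\xi_0M$, as do their adjoints, and this gives \eqref{eq: bounded}. Write $x=(x_{ij})$. Since $|t_i-t_j|\geq t_j/4$ for $i\neq j$, the commutator of $x$ with $\xi_0$ controls $\sum_{i\neq j}t_j^2\|x_{ij}\|_2^2$. The $(j+1,j)$ entry of the commutator with $\xi'$ has norm $b_j=t_j\|x_{jj}-x_{j+1,j+1}\|_2$, and
\[
t_j\|x_{jj}-x_{11}\|_2\leq\sum_{i<j}2^{-(j-i)/2}b_i .
\]
By Young's inequality this commutator controls $\sum_jt_j^2\|x_{jj}-x_{11}\|_2^2$. The commutators with $u_k\otimes e_{11}$ control $\|x_{11}-\tau(x_{11})\|_2$. Altogether they control $\|(x-\tau(x_{11}))\xi_0\|$, which is at least $\|(x-\varphi(x))\xi_0\|$.
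\end{proof}

\subsection{Ultrapowers}\label{Subsection: ultrapowers}

Suppose that $\cU$ is a nonprincipal ultrafilter on $\mathbb N$, and $\xi_0$ represents a faithful normal state. Let $H_\cU\supset H$ be the Hilbert space ultrapower, and $\cA\supset M$ the C*-algebra ultrapower of $M$. Then $H_\cU$ is an $\cA$-bimodule. Denote by $\cM$ the von Neumann algebra generated by the left action of $\cA$, and by $p$ the projection onto the closure of $\xi_0\cA$. The range of $p$ contains $H$, and $p$ commutes with $M$. We will use three results.
\begin{enumerate}
\item[(U1)] The commutant of the right action of $\cA$ is $\cM$. In particular $p\in\cM$. Moreover $a\mapsto ap$ is a normal embedding of $M$, and $Mp\subset p\cM p$ is the inclusion of $M$ into its Ocneanu ultrapower; see \cite{R02} and \cite[Section 3]{AH}.
\item[(U2)] If $M$ is full, then $(Mp)'\cap p\cM p=\mathbb Cp$ \cite[Theorem 5.2]{AH}.
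\item[(U3)] An inclusion of von Neumann algebras with trivial relative commutant has at most one normal conditional expectation \cite[Th\'eor\`eme 1.5.5]{C73}.
\end{enumerate}
For $T\in\cM$ let $E(T)$ be the compression of $T$ to $H$. It commutes with the right action of $M$, and hence it belongs to $M$. Identifying $M$ with $Mp$, we see that $E$ restricts to a normal conditional expectation from $p\cM p$ onto $M$.

\subsection{The groupoid of automorphisms}

The Polish group $U(M)$ acts continuously on $\Aut(M)$ by $u\cdot\alpha=\Ad(u)\circ\alpha$. We denote by $\cG$ the corresponding action groupoid, which is a Polish groupoid in the sense of \cite{L}. Its objects are the automorphisms of $M$, and $(u,\alpha)$ is an arrow from $\alpha$ to $\Ad(u)\circ\alpha$. The orbit space of $\cG$ is $\Out(M)$.

\section{The ground state functor}\label{Section: functor}

In this section $M$ is a full factor that is not of type I, and $\varphi$, $\xi_0,\ldots,\xi_d$, and $C$ are as in Proposition~\ref{Proposition: gap}.

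\subsection{Twisted Laplacians}

For $\alpha\in\Aut(M)$ and $x\in M$ define
\begin{align*}
\|x\|_\alpha^2&=\tfrac12\|\alpha(\xi_0)x\|^2+\tfrac12\|x\xi_0\|^2,\\
Q_\alpha(x)&=\sum_{k=0}^d\|\alpha(\xi_k)x-x\xi_k\|^2 .
\end{align*}
Let $K_\alpha$ be the Hilbert space completion of $(M,\|\cdot\|_\alpha)$. When $\varphi$ is a trace this is just $H$. Taking adjoints in \eqref{eq: bounded} and applying $\alpha$ gives $\|\alpha(\xi_k)x\|\leq C\|\alpha(\xi_0)x\|$. Therefore there is a positive operator $L_\alpha$ on $K_\alpha$ such that
\[
Q_\alpha(x)=\langle L_\alpha x,x\rangle_\alpha\quad\text{and}\quad\|L_\alpha\|\leq4(d+1)C^2 .
\]
We use this formula to extend $Q_\alpha$ to $K_\alpha$, and we denote by $\lambda(\alpha)$ the minimum of the spectrum of $L_\alpha$.

Suppose that $\beta=\Ad(u)\circ\alpha$. Since $\beta(\xi)ux=u\alpha(\xi)x$, the map $x\mapsto ux$ extends to a unitary from $K_\alpha$ onto $K_\beta$ that conjugates $L_\alpha$ to $L_\beta$. Thus $\alpha\mapsto(K_\alpha,L_\alpha)$ is a functor on $\cG$, and $\lambda$ is constant on orbits. Moreover $\lambda(\mathrm{id})=0$. The function $\lambda$ is upper semicontinuous, being the infimum of the continuous functions $\alpha\mapsto Q_\alpha(x)/\|x\|_\alpha^2$ for nonzero $x\in M$.

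\subsection{Truncations}

Fix $\alpha\in\Aut(M)$, and $x\in M$ with polar decomposition $x=w|x|$. Let $\mu_1$ be the distribution of $|x^*|$ in the state $\varphi\circ\alpha^{-1}$, let $\mu_2$ be the distribution of $|x|$ in the state $\varphi$, and put $\mu=(\mu_1+\mu_2)/2$. Call $f:[0,\infty)\to[0,\infty)$ a \emph{truncation} if it is nondecreasing and $1$-Lipschitz, and $f(0)=0$. In this case set
\[
f[x]=wf(|x|)=f(|x^*|)w .
\]
The proof of the next lemma uses joint distributions of left and right multiplications, as in \cite[Section I]{C76}.

\begin{lemma}\label{Lemma: truncation}
If $f$ and $g$ are truncations, then
\begin{enumerate}
\item $\langle f[x],g[x]\rangle_\alpha=\int fg\,d\mu$;
\item $Q_\alpha(f[x])\leq\operatorname{Re}\langle L_\alpha x,f[x]\rangle_\alpha\leq Q_\alpha(x)$;
\item $\Var(\mu_1)+\Var(\mu_2)\leq2Q_\alpha(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) holds because $f[x]g[x]^*=(fg)(|x^*|)$ and $g[x]^*f[x]=(fg)(|x|)$. For the other two consider
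\[
X=\begin{pmatrix}0&x\\x^*&0\end{pmatrix}\in M_2(M),\qquad
\Xi_k=\begin{pmatrix}\alpha(\xi_k)&0\\0&\xi_k\end{pmatrix}\in M_2(H).
\]
Left and right multiplication by $X$ are commuting self-adjoint operators on $M_2(H)$. Let $\nu$ be the sum over $k$ of their joint spectral measures at $\Xi_k$. For continuous real functions $f$ and $g$ on $\mathbb R$ we have
\begin{equation}\label{eq: joint}
\sum_k\big\langle[\Xi_k,f(X)],[\Xi_k,g(X)]\big\rangle=\int(f(s)-f(t))(g(s)-g(t))\,d\nu(s,t).
\end{equation}

Extend truncations to odd functions on $\mathbb R$. Then $f(X)$ is the off-diagonal matrix with entries $f[x]$ and $f[x]^*$, and the left hand side of \eqref{eq: joint} is $2\operatorname{Re}\langle L_\alpha f[x],g[x]\rangle_\alpha$. Thus (2) follows from
\[
(f(s)-f(t))^2\leq(s-t)(f(s)-f(t))\leq(s-t)^2 .
\]
Now take $f$ and $g$ in \eqref{eq: joint} to be the absolute value. As $|X|$ is diagonal with entries $|x^*|$ and $|x|$, we get
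\[
\sum_k\big\|[\alpha(\xi_k),|x^*|]\big\|^2+\sum_k\big\|[\xi_k,|x|]\big\|^2\leq2Q_\alpha(x).
\]
Applying \eqref{eq: gap} to $\alpha^{-1}(|x^*|)$ and to $|x|$ gives (3).
\end{proof}

\subsection{Uniqueness of ground states}

Set $\kappa=10^{-3}$. The point of the following lemma is that this threshold does not depend on $\alpha$.

\begin{lemma}\label{Lemma: simple}
For every $\alpha\in\Aut(M)$, the spectral subspace of $L_\alpha$ corresponding to $[0,\kappa]$ has dimension at most $1$.
\end{lemma}

\begin{proof}
Put $\delta=1/25$, so that $\kappa<\delta^2$. Suppose that $x\in M$ satisfies $\|x\|_\alpha=1$ and $Q_\alpha(x)\leq\delta^2$. The norms of the function $t$ in $L^2(\mu_1)$ and $L^2(\mu_2)$ are $r_1=\|\alpha(\xi_0)x\|$ and $r_2=\|x\xi_0\|$. We have $r_1^2+r_2^2=2$ and $|r_1-r_2|\leq\delta$, whence $|r_i-1|\leq\delta$. By Lemma~\ref{Lemma: truncation}(3) the standard deviation of $\mu_i$ is at most $\sqrt2\delta$. In particular the mean of $\mu_i$ is within $\sqrt2\delta$ of $r_i$. Therefore
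\[
\|t-1\|_{L^2(\mu_i)}\leq(2\sqrt2+1)\delta\leq4\delta .
\]
Let $y=f[x]$, where $f(t)=\min\{t,1\}$. Then $y$ is a contraction such that
\[
Q_\alpha(y)\leq\delta^2,\qquad\|x-y\|_\alpha\leq4\delta,\qquad\|(1-yy^*)\alpha(\xi_0)\|\leq8\delta .
\]

Suppose that $x'$ satisfies the same assumptions as $x$, and define $y'$ accordingly. Put $z=y^*y'$ and $c=\varphi(z)$, so that $|c|\leq1$. From
\[
\xi_kz-z\xi_k=(y\xi_k-\alpha(\xi_k)y)^*y'+y^*(\alpha(\xi_k)y'-y'\xi_k)
\]
and \eqref{eq: gap} we obtain $\|(z-c)\xi_0\|\leq2\delta$. Since $\|y'\xi_0-\alpha(\xi_0)y'\|\leq\delta$, we also have $\|(1-yy^*)y'\xi_0\|\leq9\delta$. The identity
\[
y'-cy=(1-yy^*)y'+y(z-c)
\]
now gives $\|(y'-cy)\xi_0\|\leq11\delta$, and hence $\|\alpha(\xi_0)(y'-cy)\|\leq13\delta$. Thus $\|x'-cx\|_\alpha\leq21\delta$.

By density, any two unit vectors $x,x'\in K_\alpha$ on which $Q_\alpha$ is at most $\kappa$ satisfy $\dist(x',\mathbb Cx)\leq21/25$. In particular they are not orthogonal.
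\end{proof}

Define
\[
\Omega=\{\alpha\in\Aut(M):\lambda(\alpha)<\kappa/2\}.
\]
This is an open $\cG$-invariant set containing the identity. If $\alpha\in\Omega$, then by Lemma~\ref{Lemma: simple} the number $\lambda(\alpha)$ is an eigenvalue of $L_\alpha$ with a one-dimensional eigenspace $\ell_\alpha$, and
\begin{equation}\label{eq: coercive}
Q_\alpha(x)-\lambda(\alpha)\|x\|_\alpha^2\geq\frac\kappa2\dist(x,\ell_\alpha)^2\qquad(x\in K_\alpha).
\end{equation}
The unit vectors of $\ell_\alpha$ are the \emph{ground states} of $\alpha$. The unitary associated with an arrow from $\alpha$ to $\beta$ maps $\ell_\alpha$ onto $\ell_\beta$. Thus $\alpha\mapsto\ell_\alpha$ is a functor on the restriction of $\cG$ to $\Omega$.

\subsection{Approximation by bounded operators}

The forms $Q_\alpha$ and $Q_\beta$ of two nearby automorphisms are close only on bounded subsets of $M$. We therefore need to approximate ground states by bounded operators, at a rate that does not depend on $\alpha$. As in elliptic regularity theory, this is done by testing the eigenvalue equation against a truncation.

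\begin{lemma}\label{Lemma: tails}
Suppose that $e$ is a ground state of $\alpha\in\Omega$, and $j\geq1$. The distance in $K_\alpha$ from $e$ to $\{y\in M:\|y\|\leq2^j\}$ is at most $2^{-j}$.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\alpha)$. Suppose that $x\in M$ and $\|x\|_\alpha=1$, and put $\eta=\|L_\alpha x-\lambda x\|_\alpha$. For $R\geq1$ consider the truncation $g_R(t)=\max\{t-R,0\}$, and set
\[
T(R)=\|g_R[x]\|_\alpha=\|g_R\|_{L^2(\mu)} .
\]
Assume that $R\geq2$. Since $\int t^2d\mu_i\leq2$, the set $(R,\infty)$ has $\mu_i$-measure at most $1/2$. By the Cauchy--Schwarz inequality the variance of $g_R$ with respect to $\mu_i$ is then at least $\frac12\int g_R^2\,d\mu_i$. Lemma~\ref{Lemma: truncation}(3), applied to $g_R[x]$, gives $T(R)^2\leq2Q_\alpha(g_R[x])$. On the support of $g_R$ we have $t\leq2g_{R/2}(t)$. Hence by the first two items of the same lemma
\begin{align*}
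T(R)^2&\leq2\operatorname{Re}\langle L_\alpha x,g_R[x]\rangle_\alpha\leq2\lambda\int tg_R\,d\mu+2\eta T(R)\\
&\leq4\lambda T(R/2)T(R)+2\eta T(R).
\end{align*}
Thus $T(R)\leq\frac12T(R/2)+2\eta$. As $T(1)\leq1$, it follows that $T(2^j)\leq2^{-j}+4\eta$.

The element $x-g_{2^j}[x]$ has operator norm at most $2^j$, and its distance from $e$ is at most $\|x-e\|_\alpha+2^{-j}+4\eta$. To conclude let $x$ tend to $e$, so that $\eta$ tends to $0$.
\end{proof}

\section{A uniformly continuous classification}\label{Section: classification}

\subsection{The local embedding theorem}

\begin{theorem}\label{Theorem: main}
Suppose that $M$ is a full factor with separable predual. Some open neighborhood of the identity in $\Out(M)$ admits a uniform embedding into a separable Hilbert space.
\end{theorem}

The proof occupies the remainder of this section. If $M$ is of type I, then $\Out(M)$ is trivial. Otherwise we keep the notation of Section~\ref{Section: functor}, and we show that the image $V$ of $\Omega$ in $\Out(M)$ is as required.

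Let $S_\alpha:K_\alpha\to H$ be the operator of norm at most $\sqrt2$ that extends $x\mapsto\alpha(\xi_0)x$. For $\alpha\in\Omega$ put $\zeta_\alpha=S_\alpha e$, where $e$ is a ground state of $\alpha$. This vector is well defined up to a scalar of modulus one. The estimate on $r_1$ in the proof of Lemma~\ref{Lemma: simple} shows that $\|\zeta_\alpha\|\geq1/2$.

Fix a countable, unital, weakly dense $*$-subalgebra $M_0$ of $M$ over $\mathbb Q(i)$, and an enumeration $(a_l)_{l\geq1}$ of the contractions in $M_0$. Define
\[
\Phi(\alpha)=\big(2^{-l}\,|\alpha(a_l)\zeta_\alpha|\big)_{l\geq1}\in\bigoplus_lH .
\]

\begin{claim-no}
$\Phi(\alpha)$ depends only on $[\alpha]$.
\end{claim-no}

\begin{proof}
If $\beta=\Ad(u)\circ\alpha$, then $S_\beta(ux)=uS_\alpha(x)$ for $x\in M$. Since $\alpha\mapsto\ell_\alpha$ is a functor, we can take $\zeta_\beta=u\zeta_\alpha$. Then $\beta(a)\zeta_\beta=u\alpha(a)\zeta_\alpha$, which has the same absolute value as $\alpha(a)\zeta_\alpha$.
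\end{proof}

In the next two claims $(\alpha_n)$ and $(\beta_n)$ are sequences in $\Omega$.

\begin{claim-no}
If $[\alpha_n^{-1}\beta_n]\to1$, then $\|\Phi(\alpha_n)-\Phi(\beta_n)\|\to0$.
\end{claim-no}

\begin{proof}
The quotient map onto $\Out(M)$ is open. After changing each $\beta_n$ within its class we can therefore assume that $\alpha_n^{-1}\beta_n\to1$. This means that $\|\alpha_n(\xi)-\beta_n(\xi)\|\to0$ for every $\xi\in H$. Choose integers $j_n\to\infty$ so slowly that
\begin{equation}\label{eq: slow}
2^{j_n}\|\alpha_n(\xi)-\beta_n(\xi)\|\to0
\end{equation}
for every $\xi$ in the countable set $\{\xi_0,\ldots,\xi_d\}\cup M_0\xi_0$.

Let $e_n$ be a ground state of $\alpha_n$. By Lemma~\ref{Lemma: tails} there are $x_n\in M$ with $\|x_n\|\leq2^{j_n}$ and $\|x_n-e_n\|_{\alpha_n}\to0$. From \eqref{eq: slow} and the uniform bound on $\|L_\alpha\|$ we get
\[
\|x_n\|_{\beta_n}\to1\quad\text{and}\quad Q_{\beta_n}(x_n)-\lambda(\alpha_n)\to0 .
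\]
In particular $\limsup_n(\lambda(\beta_n)-\lambda(\alpha_n))\leq0$, and by symmetry $\lambda(\beta_n)-\lambda(\alpha_n)\to0$. By \eqref{eq: coercive} there are then ground states $e_n'$ of $\beta_n$ with $\|x_n-e_n'\|_{\beta_n}\to0$. For $a\in M_0$ we conclude, using \eqref{eq: slow} again, that
\begin{align*}
\alpha_n(a)S_{\alpha_n}e_n&=\alpha_n(a\xi_0)x_n+o(1)=\beta_n(a\xi_0)x_n+o(1)\\
&=\beta_n(a)S_{\beta_n}e_n'+o(1)
\end{align*}
in the norm of $H$. The claim follows from \eqref{eq: PS}.
\end{proof}

\begin{claim-no}
If $\|\Phi(\alpha_n)-\Phi(\beta_n)\|\to0$, then $[\alpha_n^{-1}\beta_n]\to1$.
\end{claim-no}

\begin{proof}
Put $\gamma_n=\alpha_n^{-1}\beta_n$. It is enough to show that $[\gamma_n]\to1$ along an arbitrary nonprincipal ultrafilter $\cU$. We use the notation of Subsection~\ref{Subsection: ultrapowers}. The sequence $(\gamma_n)$ defines a unitary $\gamma$ of $H_\cU$ normalizing $\cA$ and $\cM$. Write $\gamma(T)=\gamma T\gamma^*$ and $q=\gamma(p)$. The range of $q$ is the closure of $(\gamma\xi_0)\cA$.

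Let $\theta,\theta'\in H_\cU$ be the vectors represented by
\[
\theta_n=\alpha_n^{-1}(\zeta_{\alpha_n})\quad\text{and}\quad\theta_n'=\alpha_n^{-1}(\zeta_{\beta_n}).
\]
Both are nonzero. By Lemma~\ref{Lemma: tails}, for all $j$ and $n$ the vector $\theta_n$ is within $2^{1-j}$ of a vector $\xi_0y$ with $\|y\|\leq2^j$. Hence $\theta\in pH_\cU$. In the same way $\theta'\in qH_\cU$.

By the hypothesis and \eqref{eq: PS}, for every $a\in M_0$ we have
\[
\|\rho_{a\theta_n}-\rho_{\gamma_n(a)\theta_n'}\|=\|\rho_{\alpha_n(a)\zeta_{\alpha_n}}-\rho_{\beta_n(a)\zeta_{\beta_n}}\|\to0 .
\]
Polarizing, we obtain
\[
\langle a\theta b,a'\theta b'\rangle=\langle\gamma(a)\theta'b,\gamma(a')\theta'b'\rangle\qquad(a,a'\in M_0,\ b,b'\in\cA).
\]
Therefore there is a nonzero partial isometry $v$, having the closed span of $M_0\theta\cA$ as initial space, such that $v(a\theta b)=\gamma(a)\theta'b$. It commutes with the right action of $\cA$, and so $v\in\cM$ by (U1). Moreover $v^*v\leq p$, $vv^*\leq q$, and $va=\gamma(a)v$ for $a\in M_0$. Since $a\mapsto ap$ and $a\mapsto\gamma(a)q$ are normal, the last identity holds for every $a\in M$. The nonzero projections $v^*v$ and $\gamma^{-1}(vv^*)$ of $p\cM p$ thus commute with $Mp$. By (U2) we have $v^*v=p$ and $vv^*=q$.

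It follows that $T\mapsto E(\gamma^{-1}(vTv^*))$ is a normal conditional expectation from $p\cM p$ onto $M$. By (U2) and (U3) it is equal to $E$. Evaluating both at $v^*Tv$ gives $E(v^*Tv)=E(\gamma^{-1}(T))$ for every $T\in\cM$. In other words
\begin{equation}\label{eq: states}
\langle Tv\xi,v\xi\rangle=\langle T\gamma\xi,\gamma\xi\rangle\qquad(T\in\cM,\ \xi\in H).
\end{equation}

Fix a finite set $F\subset H$ of unit vectors and $\eta>0$. By the Kaplansky density theorem $v$ can be approximated on $F$ by contractions of $\cA$. Since $v$ is isometric on $H$, Lemma~\ref{Lemma: unitary} then provides a sequence $u=(u_n)$ of unitaries of $M$ such that $\|u\xi-v\xi\|<\eta$ for $\xi\in F$. Testing \eqref{eq: states} on all sequences of contractions we get
\[
\lim_{n\to\cU}\|\psi_\xi\circ\Ad(u_n)^{-1}-\psi_\xi\circ\gamma_n^{-1}\|\leq2\eta\qquad(\xi\in F).
\]
Every normal state has the form $\psi_\xi$. Thus, given a neighborhood of the identity in $\Aut(M)$, a suitable choice of $F$ and $\eta$ ensures that it contains $\Ad(u_n)^{-1}\gamma_n$ for $\cU$-almost every $n$. Hence $[\gamma_n]\to1$ along $\cU$.
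\end{proof}

The three claims show that $\Phi$ induces a uniform embedding of $V$, and Theorem~\ref{Theorem: main} is proved.

\section{Groups that cannot be realized}\label{Section: excluded}

\subsection{Interlacing tuples}

Denote by $[\mathbb N]^k$ the set of increasing $k$-tuples of positive integers. A pair $(\bar m,\bar n)$ of such tuples is \emph{interlacing} if $m_1<n_1<m_2<\cdots<m_k<n_k$, and \emph{separated} if $m_k<n_1$. The following lemma is a form of the stability of Hilbert space; see \cite{KM,R83,Ka}. We include its short proof.

\begin{lemma}\label{Lemma: interlacing}
Suppose that $G$ is a Polish group, $V\subset G$ embeds uniformly into a Hilbert space, and $f_k:[\mathbb N]^k\to V$ for $k\geq1$. Assume that $f_k(\bar m)^{-1}f_k(\bar n)\to1$ as $k\to\infty$, uniformly over interlacing pairs. Then there are separated pairs $(\bar m^k,\bar n^k)$ such that $f_k(\bar m^k)^{-1}f_k(\bar n^k)\to1$.
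\end{lemma}

\begin{proof}
Let $\Phi$ be a bounded uniform embedding of $V$, and $h_k=\Phi\circ f_k$. The supremum $\delta_k$ of $\|h_k(\bar m)-h_k(\bar n)\|$ over interlacing pairs tends to $0$. Fix $k$ and a nonprincipal ultrafilter $\cU$, and put
\[
w=\lim_{m_1\to\cU}\cdots\lim_{m_k\to\cU}h_k(\bar m),\qquad A=\lim_{m_1\to\cU}\cdots\lim_{m_k\to\cU}\|h_k(\bar m)\|^2,
\]
where the limits defining $w$ are weak. Split the variables $i_1<\cdots<i_{2k}$ into two $k$-tuples $\bar m$ and $\bar n$ according to a fixed pattern. As the inner product is separately weakly continuous,
\[
\lim_{i_1\to\cU}\cdots\lim_{i_{2k}\to\cU}\|h_k(\bar m)-h_k(\bar n)\|^2=2A-2\|w\|^2,
\]
whatever the pattern is. The interlacing pattern shows that this number is at most $\delta_k^2$. The separated pattern then gives a separated pair with $\|h_k(\bar m^k)-h_k(\bar n^k)\|\leq\delta_k+1/k$.
\end{proof}

\subsection{The group \texorpdfstring{$c_0$}{c0}}

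\begin{proposition}\label{Proposition: c0}
Suppose that $M$ is a full factor, and $\pi:c_0\to\Out(M)$ is a continuous homomorphism. For every sufficiently small $r>0$ there are $x_k\in c_0$ such that $\|x_k\|=r$ and $\pi(x_k)\to1$.
\end{proposition}

\begin{proof}
Let $V$ be the neighborhood given by Theorem~\ref{Theorem: main}, and suppose that $\pi$ maps the closed ball of radius $r$ into $V$. Let $s_j$ be the sum of the first $j$ vectors of the canonical basis, and put $z(\bar m)=\frac rk\sum_is_{m_i}$ for $\bar m\in[\mathbb N]^k$. Then $\|z(\bar m)\|=r$. The norm of $z(\bar n)-z(\bar m)$ is $r/k$ for interlacing pairs and $r$ for separated pairs. Apply Lemma~\ref{Lemma: interlacing} to $\pi\circ z$.
\end{proof}

\begin{corollary}\label{Corollary: c0}
None of the following Polish groups is isomorphic to a topological subgroup of the outer automorphism group of a full factor:
\begin{enumerate}
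\item the additive group of $c_0$;
\item a universal Polish group, such as the isometry group of the Urysohn space or the homeomorphism group of the Hilbert cube;
\item the unitary group of an infinite-dimensional separable unital C*-algebra, with the norm topology.
\end{enumerate}
\end{corollary}

\begin{proof}
Item (1) is immediate from Proposition~\ref{Proposition: c0}, and it implies (2). An infinite-dimensional C*-algebra contains pairwise orthogonal positive elements $h_1,h_2,\ldots$ of norm one. The continuous homomorphism $x\mapsto\exp(i\sum_jx_jh_j)$, defined on real $c_0$, sends every vector of norm $r\leq1$ to a unitary at distance $|e^{ir}-1|$ from $1$. Hence (3) follows from Proposition~\ref{Proposition: c0} as well.
\end{proof}

\subsection{Homeomorphisms of the interval}

Megrelishvili proved that $\Homeo$ has no nontrivial continuous unitary representation \cite{Me}. It has therefore no nontrivial continuous action on a factor. This does not apply to homomorphisms into $\Out(M)$, which need not lift to actions.

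\begin{theorem}\label{Theorem: Homeo}
If $M$ is a full factor, then every group homomorphism $\pi:\Homeo\to\Out(M)$ is trivial.
\end{theorem}

\begin{proof}
By a theorem of Rosendal and Solecki \cite{RS}, every homomorphism from $\Homeo\cong\mathrm{Homeo}_+(\mathbb R)$ to a separable topological group is continuous. Thus $\pi$ is continuous. Let $V$ be as in Theorem~\ref{Theorem: main}. Pick a closed interval $I$ so short that $\pi$ maps into $V$ the group $G_I$ of homeomorphisms supported in $I$. We claim that $\pi(h)=1$ whenever $h$ has compact support in the interior of $I$. This is enough, because the conjugates of such elements are all the homeomorphisms with compact support in $(0,1)$, and these are dense.

To prove the claim we work inside $G_I$ and rescale $I$ to be $[0,1]$. Put $t_j=1-2^{-j}$, and let $\chi_j$ be a continuous nondecreasing function equal to $0$ on $[0,t_j]$ and to $1$ on $[t_{j+1},1]$. For $\bar m\in[\mathbb N]^k$ define $F_{\bar m}\in G_I$ by
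\[
F_{\bar m}(t)=\frac1{k+1}\Big(t+\sum_{i=1}^k\chi_{m_i}(t)\Big).
\]
If $(\bar m,\bar n)$ is interlacing, then $\chi_{m_1}\geq\chi_{n_1}\geq\chi_{m_2}\geq\cdots\geq\chi_{n_k}$, and hence
\[
\|F_{\bar m}F_{\bar n}^{-1}-\mathrm{id}\|_\infty=\|F_{\bar m}-F_{\bar n}\|_\infty\leq\frac1{k+1}.
\]
Apply Lemma~\ref{Lemma: interlacing} to $f_k(\bar m)=\pi(F_{\bar m}^{-1})$. We obtain separated pairs such that $g_k=F_{\bar m^k}F_{\bar n^k}^{-1}$ satisfies $\pi(g_k)\to1$.

For a separated pair we have $F_{\bar n}(t_{n_1})\leq\frac1{k+1}$ and $F_{\bar m}(t_{n_1})\geq\frac k{k+1}$. Thus $g_k$ maps $[\frac1{k+1},1]$ into $[\frac k{k+1},1]$. If $h$ has compact support in the interior of $I$, then for large $k$ the conjugate $g_khg_k^{-1}$ is supported in $[\frac k{k+1},1]$, and so it tends to the identity. Therefore
\[
\pi(h)=\pi(g_k)^{-1}\pi(g_khg_k^{-1})\pi(g_k)\to1 .\qedhere
\]
\end{proof}

This limits the functorial classification of some of the groupoids considered in \cite{L}. Denote by $\mathbf{Full}$ the groupoid of full factors, with isomorphisms modulo inner automorphisms as arrows.

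\begin{corollary}
There is no faithful functor to $\mathbf{Full}$ from the groupoid of separable commutative C*-algebras, or from the groupoid of complete separable metric spaces and surjective isometries.
\end{corollary}

\begin{proof}
In both groupoids the automorphism group of the object $C[0,1]$ contains $\Homeo$.
\end{proof}

\subsection{Factors that are not full}

The following lemma is a variant of the usual construction of outer automorphisms from central sequences.

\begin{lemma}\label{Lemma: torsion}
If $M$ is a factor that is not full, then $\Out(M)$ has an element of order $2$.
\end{lemma}

\begin{proof}
Fix a faithful normal state $\varphi$. The asymptotic centralizer of $M$ is nontrivial \cite[Section 3]{C74}, and its projections are represented by sequences of projections \cite[Proposition 1.1.3]{C75}. Hence there are projections $p_n\in M$ such that $\Ad(1-2p_n)\to\mathrm{id}$ and $\varphi(p_n)$ converges to a point of $(0,1)$.

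We can arrange that the $p_n$ commute with the members of any given finite partition of unity $(e_i)$ into projections. Indeed $[p_n,e_i]\to0$ strongly, and so $b_n=\sum_ie_ip_ne_i$ satisfies $b_n-p_n\to0$ strongly. Then $\langle(b_n-b_n^2)\xi,\xi\rangle\to0$ for every $\xi\in H$. Since $|1_{[1/2,1]}(t)-t|\leq2(t-t^2)$ on $[0,1]$, the projections $p_n'=1_{[1/2,1]}(b_n)$ satisfy $p_n'-p_n\to0$ strongly. Thus they can be used in place of the $p_n$.

Fix a compatible complete metric $D$ on $\Aut(M)$. By the above we can recursively choose commuting self-adjoint unitaries $s_n$ with $\sup_n|\varphi(s_n)|<1$ such that $D(g\Ad(s_n),g)<2^{-n}$ for every $g$ in the finite group generated by $\Ad(s_1),\ldots,\Ad(s_{n-1})$. The formula
\[
\sigma(t)=\lim_n\Ad(s_1^{t_1}\cdots s_n^{t_n})
\]
defines a continuous homomorphism $\sigma:(\mathbb Z/2\mathbb Z)^{\mathbb N}\to\Aut(M)$.

Suppose that all values of $\sigma$ are inner. The map $U(M)/\mathbb T\to\Aut(M)$ is a continuous injection of Polish groups. Hence $\sigma$ lifts to a Borel homomorphism into $U(M)/\mathbb T$, which must be continuous \cite[Theorems 15.1 and 9.10]{K}. Then $s_n\to1$ modulo scalars, contradicting $\sup_n|\varphi(s_n)|<1$. Therefore some $[\sigma(t)]$ has order $2$.
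\end{proof}

\begin{theorem}\label{Theorem: abstract}
There is no factor $M$ with separable predual such that $\Out(M)$ is isomorphic to $\Homeo$ as an abstract group.
\end{theorem}

\begin{proof}
Such a factor cannot be full by Theorem~\ref{Theorem: Homeo}. On the other hand it must be full by Lemma~\ref{Lemma: torsion}, since $\Homeo$ is torsion-free.
\end{proof}

\section{Treeable groupoids and global embeddings}\label{Section: treeable}

\subsection{A profinite action of the free group}

We now show that the neighborhood in Theorem~\ref{Theorem: main} cannot be replaced by the whole group. The example rests on a principle that also lies behind the lifting property of treeable groupoids in \cite{L}: a functor out of such a groupoid can be prescribed arbitrarily on a treeing.

Let $\Gamma$ be the subgroup of $SL_2(\mathbb Z)$ generated by
\[
a=\begin{pmatrix}1&2\\0&1\end{pmatrix}\quad\text{and}\quad b=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
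\]
It is free on $a$ and $b$, and it has finite index. Let $X$ be the closure of $\Gamma$ in $SL_2(\mathbb Z_3)$, endowed with the Haar measure. The translation action of $\Gamma$ on $X$ is free, and it has spectral gap by Selberg's theorem; see \cite[Chapter 4]{Lu}. The crossed product by a free strongly ergodic action of a group that is not inner amenable is full \cite{Ch}. Thus $M=L^\infty(X)\rtimes\Gamma$ is a full II$_1$ factor.

\begin{theorem}\label{Theorem: global}
For this factor $M$, the group $\Out(M)$ has no uniform embedding into a Hilbert space. In particular it is not a topological subgroup of the unitary group of a separable Hilbert space.
\end{theorem}

\begin{proof}
Let $Z$ be the group of measurable functions $X\times\{a,b\}\to\{\pm1\}$, with the topology of convergence in measure. As $\Gamma$ is free, every $c\in Z$ extends to a functor from $\Gamma\ltimes X$ to $\{\pm1\}$. It therefore defines an automorphism $\theta_c$ of $M$ that fixes $L^\infty(X)$ pointwise and sends $u_s$ to $u_sc(\cdot,s)$ for $s\in\{a,b\}$. The map $c\mapsto\theta_c$ is a continuous homomorphism, and it sends coboundaries to inner automorphisms.

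The automorphism $\theta_{-1}$ given by the constant function $-1$ is outer. Indeed a unitary $w$ implementing it would belong to $L^\infty(X)$ and satisfy $w\circ a=-w$. This is impossible, since the odd powers $a^{3^n}$ tend to the identity in $X$.

Let $Y_n$ be the Cayley graph of the image of $\Gamma$ in $SL_2(\mathbb Z/3^n\mathbb Z)$, and $E_n$ its set of edges. The girth $g_n$ of $Y_n$ tends to infinity. We regard $Z_n=\{\pm1\}^{E_n}$ as a finite subgroup of $Z$. Suppose that $\Psi$ is a bounded uniform embedding of $\Out(M)$, and put $f(c)=\Psi([\theta_c])$. On $Z_n$ consider the Walsh expansion
\[
f(c)=\sum_{S\subset E_n}\hat f_n(S)\prod_{e\in S}c(e).
\]
Changing the sign of $c$ on all the edges at one vertex multiplies $c$ by a coboundary, and so it does not change $f(c)$. Hence $\hat f_n(S)=0$ unless every vertex has even degree in $S$. A nonempty set $S$ with this property contains a cycle, and thus $|S|\geq g_n$.

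For large $n$ let $c,c',c''$ be independent random elements of $Z_n$, where $c$ and $c'$ are uniform, while the coordinates of $c''$ are independently equal to $-1$ with probability $\varepsilon_n=g_n^{-1/2}$. As in \cite{KN},
\begin{align*}
\mathbb E\|f(cc'')-f(c)\|^2&=2\sum_{S}\big(1-(1-2\varepsilon_n)^{|S|}\big)\|\hat f_n(S)\|^2\\
&\geq\big(1-(1-2\varepsilon_n)^{g_n}\big)\,\mathbb E\|f(cc')-f(c)\|^2 .
\end{align*}
As $n\to\infty$, the element $c''$ tends to $1$ in $Z$ in probability, and so the left hand side tends to $0$. Since $(1-2\varepsilon_n)^{g_n}\to0$, the last expectation tends to $0$ too. Because $\Psi$ is a uniform embedding, it follows that $[\theta_{c'}]\to1$ in probability. But $-c'$ has the same distribution as $c'$, and $\theta_{-1}=\theta_{c'}\theta_{-c'}$. Hence $[\theta_{-1}]=1$, which is a contradiction.

For the last assertion, observe that if $(\eta_l)$ is an orthonormal basis, then $u\mapsto(2^{-l}u\eta_l)_l$ is a uniform embedding of the unitary group.
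\end{proof}

\section{Remaining questions}\label{Section: problems}

Theorem~\ref{Theorem: main} gives a necessary condition for a Polish group to be the outer automorphism group of a full factor. We do not know how far this condition is from being sufficient.

\begin{problem}
Suppose that a neighborhood of the identity in a Polish group $G$ embeds uniformly into a Hilbert space. Is $G$ isomorphic to $\Out(M)$, or at least to a closed subgroup of $\Out(M)$, for some full II$_1$ factor $M$?
\end{problem}

The spaces $\ell_p$ for $2<p<\infty$ are natural test cases. Their unit balls embed uniformly into a Hilbert space through the Mazur map, so that our obstruction does not apply to them.

\begin{problem}
Is there a full factor whose outer automorphism group contains the additive group of $\ell_4$ as a closed subgroup?
\end{problem}

Our proof uses the linear structure of $M$ in order to pass from approximate intertwiners to an eigenvector. The full group of an equivalence relation has no such structure.

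\begin{problem}
Suppose that $R$ is an ergodic probability measure preserving countable equivalence relation whose full group is closed in its automorphism group. Does the conclusion of Theorem~\ref{Theorem: main} hold for $\Out(R)$?
\end{problem}

\end{document}
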